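\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\id}{\mathit{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hypersurfaces without closed characteristics]{Hypersurfaces without closed characteristics are $C^0$-dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed orientable hypersurface in a symplectic manifold of dimension at least six is a $C^0$-limit of smooth hypersurfaces which are isotopic to it and carry no closed characteristics. Thus the Hamiltonian Seifert conjecture fails near every energy level, and Wilson's theorem on flows without periodic orbits has a Hamiltonian counterpart. The perturbed flow can be chosen to have positive metric entropy. In dimension four we obtain hypersurfaces with finitely many closed characteristics.
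\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

This note is about energy levels without periodic orbits. We show that in dimension six and higher such levels can be found everywhere, whatever the topology of the level and the dynamics on it.

More precisely, let $Y$ be a closed orientable hypersurface in a symplectic manifold $(M^{2n},\omega)$. When $2n\geq 6$, we construct a smooth hypersurface without closed characteristics which is isotopic and arbitrarily $C^0$-close to $Y$. It follows, for instance, that every closed almost contact manifold of dimension at least five carries a Hamiltonian structure without closed characteristics, in every homotopy class and every cohomology class.

The model for this statement is Wilson's theorem \cite{Wi}: on a closed manifold of dimension at least four, every non-vanishing vector field is homotopic to one without periodic orbits. The first counterexamples to the Hamiltonian Seifert conjecture are due to Ginzburg \cite{Gi95,Gi97} and Herman \cite{He}, and a simpler one to Kerman \cite{Ke}. In dimension four there is a $C^2$-smooth counterexample \cite{GG}, and a smooth one has recently been announced in \cite{S}. The general theorem behind the examples in dimension at least six says that the closed characteristics of $Y$ can be destroyed \emph{provided that there are finitely many of them}; see Theorem \ref{thm:G}.

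This hypothesis is very restrictive, and it cannot be reached by Wilson's method. His plugs trap open sets of orbits, which is impossible when a volume is preserved. A conservative plug traps a set of measure zero and leaves the other orbits, for instance most periodic orbits of a horseshoe, intact. Flows with finitely many closed characteristics have therefore been produced case by case. Among them are the irrational ellipsoids, Katok's Finsler metrics \cite{Ka} and the hypersurfaces of Laudenbach \cite{La} and Cieliebak \cite{Ci}. G.~Kuperberg \cite{Ku} constructed a volume-preserving flow with finitely many closed orbits on every closed three-manifold, by surgery on a linear flow on $\T^3$. As far as we know, it has remained open whether the finiteness hypothesis can be dropped, even if one only asks for some aperiodic Hamiltonian structure on the given manifold. We refer to the surveys \cite{Gi99,Gi01} for the background.

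Our starting point is a mechanism that removes all periodic orbits at once. It was used by \c Cineli \cite{Cin} to construct a generalized pseudo-rotation with positive entropy. There a first integral, the distinguished coordinate on Zehnder's torus \cite{Ze}, drives an irrational rotation. Any dynamics can be coupled to this drift, and an orbit can close up only where the drift stops. The mechanism relies on the symplectic class being irrational; see also \cite{Us}. It is not available in a Darboux chart, where a smooth cut-off of an irrational rotation passes through all intermediate angles and creates periodic points.

We get around this by not cutting off at all. We build a plug which is coupled to the transverse variables only through a first integral, and in which the amount of drift \emph{jumps} from one level of the integral to the next. Its holonomy is a rigid rotation of a ball, extended by the identity. Such discontinuous rotations generate a very large group. We show that this group is large enough to undo the return map of any characteristic flow, up to a small remainder. The remainder is then coupled to an irrational rotation, where it is harmless for the same reason as in \cite{Cin}.

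Several ingredients have close relatives in the literature. The two halves of our plug are nearly mirror images as in \cite{Wi}, and the use of a slight asymmetry to produce a twist goes back to \cite{Ku}. Generating three-cycles by commutators is a standard device in the theory of topological full groups; see \cite{Ne}. The obstruction to undoing a return map, which we prove to vanish, is an analogue of the Sah--Arnoux--Fathi invariant of interval exchanges \cite{Ar}.

\section{Main results}
\label{sec:results}

The construction takes the following data:
\begin{itemize}
\item[--] a symplectic manifold $(M,\omega)$ of dimension $2n\geq 4$, with an auxiliary metric,
\item[--] a closed connected orientable hypersurface $Y\subset M$, and a number $\eps>0$,
\item[--] a closed symplectic manifold $N$ of dimension $2n-2$, which may be empty, and a symplectomorphism $\psi$ of $N$ without periodic points.
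\end{itemize}
The last item prescribes a part of the new dynamics. It can be ignored by taking $N=\emptyset$.

\begin{Theorem}
\label{thm:main}
There is a $C^\infty$-embedding $Y\to M$, with image $Y'$, which has the following properties:
\begin{enumerate}
\item it is isotopic to the inclusion and $\eps$-close to it in the $C^0$-distance,
\item $Y'$ has finitely many closed characteristics, and none if $2n\geq 6$,
\item there is a piecewise symplectic embedding $\iota$ of $N$ into a transversal of $Y'$ such that, for almost all $x\in N$, the characteristic through $\iota(x)$ first returns to $\iota(N)$ at $\iota(\psi(x))$.
\end{enumerate}
\end{Theorem}

The terms in \textit{(3)} are defined in Section \ref{sec:prelim}. A disconnected hypersurface can be treated one component at a time.

\begin{Example}
The theorem applies to the boundary of every compact smooth domain in $\R^{2n}$. It also applies to the unit cotangent bundle of a closed negatively curved manifold, where the closed characteristics are dense and persist under all $C^2$-small perturbations of the hypersurface.
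\end{Example}

Let us outline the proof. We choose a finite union $D$ of transverse balls which meets all characteristics of $Y$. The return map $P$ of $D$ is a piecewise symplectic bijection. In Section \ref{sec:plug} we show that any product of rotations of balls is the holonomy of an arbitrarily $C^0$-small perturbation. In Section \ref{sec:rot} we show that these products include all cyclic permutations of three congruent pieces. In Section \ref{sec:vanishing} we prove, by a cobordism argument, that $P$ is a product of transpositions of pieces once $D$ is large enough. Together these facts allow us to replace $P$ by a map of the form $z\mapsto\pm e^{2\pi i a}z$, with $a$ irrational, on each ball. The few surviving closed characteristics are removed in Section \ref{sec:end}.

\begin{Corollary}
\label{cor}
Assume that $2n\geq 6$.
\begin{enumerate}[label=(\roman*)]
\item Every Hamiltonian structure on a closed orientable $(2n-1)$-manifold is homotopic, through cohomologous Hamiltonian structures, to one without closed characteristics.
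\item On such a manifold, every two-form of maximal rank is homotopic through such forms to a Hamiltonian structure without closed characteristics, in any prescribed cohomology class. In particular, every closed almost contact $(2n-1)$-manifold carries a smooth volume-preserving flow without fixed points or periodic orbits.
\item Let $H\colon M\to\R$ be proper and let $E$ be a finite set of regular values. There are diffeomorphisms $\Phi$ of $M$, with $H\circ\Phi$ arbitrarily $C^0$-close to $H$, such that $H\circ\Phi$ has no periodic orbits with energy in $E$.
\item Every closed orientable hypersurface in $M$ is a $C^0$-limit of hypersurfaces without closed characteristics whose flows have positive entropy with respect to the Liouville measure.
\end{enumerate}
\end{Corollary}

For \textit{(i)}, apply the theorem to $Y\times\{0\}$ in $Y\times(-\delta,\delta)$ with the form $\omega+d(r\lambda)$, where $\lambda$ is a one-form not vanishing on $\ker\omega$. Part \textit{(ii)} follows from \textit{(i)} and McDuff's theorem (F4) below. For \textit{(iii)}, apply the theorem inside thin disjoint neighborhoods of the levels and extend the isotopies. For \textit{(iv)}, let $\psi$ be the product of an Anosov automorphism of $\T^2$ and an irrational translation of $\T^{2n-4}$. By \textit{(3)}, the flow on an invariant set of positive measure is a special flow over $\psi$, so its entropy is positive by Abramov's formula.

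\begin{Remark}
Theorem \ref{thm:main} is sharp in two ways. The perturbation cannot be $C^1$-small in general, since a hypersurface $C^1$-close to the round sphere in $\R^{2n}$ is star-shaped and has a closed characteristic. Nor can an interval of levels be made aperiodic in $\R^{2n}$, by the almost existence theorem. See \cite{HZ} for both facts. In dimension four we prove only finiteness; the result of \cite{S} is not used here.
\end{Remark}

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and notation}
\label{sec:conv}

We set $m=n-1\geq 1$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$, and $\varphi_H^s$ is the flow of $X_H$. A \emph{Hamiltonian structure} on a closed oriented manifold $Y^{2m+1}$ is a closed two-form $\omega$ of maximal rank. Its kernel is an oriented line field. We choose a positive vector field spanning it, and call the orbits \emph{characteristics}. A \emph{transversal} is an embedded hypersurface in $Y$ transverse to the characteristics. Transversals are symplectic, and so are the holonomy maps between them.

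A \emph{ball} in a symplectic $2m$-manifold is a closed round ball in $\C^m$ together with a symplectic embedding of a neighborhood of it. A ball in $Y$ is a ball in some transversal. A \emph{half-space} is a set $\{f\geq0\}$, where $f$ is a smooth function without critical points, defined locally.

A relatively compact open subset $\Delta$ of a transversal is the slice $t=0$ of a flow box $\Delta\times(-\delta,\delta)$. If $Y\subset M$, the coisotropic neighborhood theorem extends the box, for small $\delta$, to a chart
\begin{equation}
\label{eq:box}
\big(\Delta\times(-\delta,\delta)^2,\ \omega|_\Delta+dt\wedge dy\big)
\end{equation}
of $M$ in which $Y=\{y=0\}$. Over the graph of a smooth function $y=u(z,t)$ the characteristics are spanned by $\partial_t+X_{u(\cdot,t)}$.

We use the following known results.
\begin{enumerate}[label=(F\arabic*)]
\item Let $\Delta$ be a connected symplectic manifold. Finitely many germs of symplectomorphisms $(\Delta,p_i)\to(\Delta,q_i)$, with the $p_i$ distinct and the $q_i$ distinct, are induced by one compactly supported Hamiltonian diffeomorphism. Any two germs of half-spaces at boundary points are symplectomorphic. These are standard consequences of Darboux's theorem and the connectedness of $\mathrm{Sp}(2m)$.
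\item (Banyaga \cite{Ba}.) In the group of compactly supported Hamiltonian diffeomorphisms of $\R^{2m}$, the kernel of the Calabi homomorphism is perfect.
\item (Gromov; see \cite[Sec.\ 10.2]{EM}.) On a connected open manifold, every non-degenerate two-form is homotopic through such forms to a symplectic form in any given cohomology class.
\item (McDuff \cite{Mc}; see \cite[Sec.\ 10.4]{EM}.) On a closed odd-dimensional manifold, the inclusion of the Hamiltonian structures in a given cohomology class into the two-forms of maximal rank is a weak homotopy equivalence.
\end{enumerate}

\begin{Theorem}[Ginzburg \cite{Gi97}; see also \cite{He,Ke}]
\label{thm:G}
Let $2n\geq6$ and let $Y\subset M$ be a closed orientable hypersurface with finitely many closed characteristics. Then there are embeddings $Y\to M$, isotopic and arbitrarily $C^0$-close to the inclusion, whose images have no closed characteristics. They differ from the inclusion only in arbitrarily small flow boxes, one around a chosen point of each closed characteristic. A characteristic which crosses such a box leaves it at the same point as it did before the perturbation.
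\end{Theorem}

\subsection{Piecewise symplectic maps}
\label{sec:pieces}

A \emph{piece} is a relatively compact subset $A$ of a symplectic $2m$-manifold which, near every point of the manifold, is a finite Boolean combination of half-spaces. Pieces are closed under finite unions, intersections and differences. An injective map defined on a piece $A$ is \emph{piecewise symplectic} if $A$ is a finite disjoint union of pieces $A_i$ such that the map on $A_i$ extends to a symplectic embedding of a neighborhood of $\bar A_i$. Such maps send pieces to pieces, and their compositions and inverses are piecewise symplectic. A piecewise symplectic bijection of a piece will be extended by the identity whenever convenient.

By intersecting with small balls we can cut a piece into finitely many pieces of small diameter. In particular, every piece embeds piecewise symplectically into $\R^{2m}$, and into the disjoint union of sufficiently many copies of any given ball.

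Let $\phi_1,\dots,\phi_l$ be piecewise symplectic embeddings of a piece $A$ with disjoint images. A permutation $s$ of $\{1,\dots,l\}$ defines a bijection
\[
s_A\colon \phi_i(x)\mapsto\phi_{s(i)}(x),\qquad x\in A.
\]
We call $s_A$ a \emph{transposition} or a \emph{three-cycle} if $s$ is one. Conjugates of transpositions are transpositions, and likewise for three-cycles.

Let $\Lambda$ be the group of all piecewise symplectic bijections of pieces of $\R^{2m}$, modulo the subgroup generated by transpositions. A transposition can move the support of one map off the support of another, so $\Lambda$ is abelian. We write it additively.

A piecewise symplectic bijection $P$ of any piece $A$ has a class $[P]\in\Lambda$, defined by embedding $A$ into $\R^{2m}$. Two embeddings with disjoint images are exchanged by a transposition, so the class does not depend on the embedding. It is invariant under conjugation and additive under compositions and disjoint unions. By definition, $[P]=0$ if and only if $P\sqcup\id_{A'}$ is a product of transpositions of $A\sqcup A'$ for some piece $A'$.

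\begin{Lemma}
\label{lem:tower}
Let $P$ be a piecewise symplectic bijection of $A$, and let $B\subset A$ be a piece such that finitely many of the sets $P^j(B)$, $j\geq 0$, cover $A$. Then the first return map $P_B$ of $B$ is piecewise symplectic, and $P=P_B\circ c$, where $c$ is a product of transpositions of $A$. In particular, $[P]=[P_B]$.
\end{Lemma}

\begin{proof}
The return times to $B$ are bounded, and the set $B_k$ of points with return time $k$ is a piece. The sets $P^j(B_k)$, $0\leq j<k$, partition $A$. Let $c=P$ on $P^j(B_k)$ for $j<k-1$, and $c=P^{1-k}$ on $P^{k-1}(B_k)$. Then $c$ permutes the floors of each tower cyclically, and $P=P_B\circ c$.
\end{proof}

\begin{Lemma}
\label{lem:calabi}
Every compactly supported Hamiltonian diffeomorphism of $\R^{2m}$ has class zero.
\end{Lemma}

\begin{proof}
By (F2) the class depends only on the Calabi invariant. So it is enough to find $G\geq0$, $G\not\equiv 0$, with compact support and $[\varphi_G^s]=0$ for all $s$. Let $(I,\theta)$ be the action-angle coordinates with $I_j=\pi|z_j|^2$. Choose a smooth function $\beta\geq0$ supported in $(1,3)$ with $\beta(r)+\beta(r+1)=1$ for $r\in[1,2]$. Set $G=\prod_j\beta(I_j)$.

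The support of $G$ is covered by the disjoint invariant pieces $\{I\in e+[1,2)^m\}$, $e\in\{0,1\}^m$. A translation in $I$ identifies each of them with $\{I\in[1,2)^m\}$. Hence $[\varphi_G^s]$ is the class of the product of the time-$s$ maps of the commuting functions $G(I+e)$ on this last piece. These functions add up to $1$ there, so the product is the identity.
\end{proof}

\subsection{Sections and return maps}
\label{sec:sections}

Let $(Y,\omega)$ be a Hamiltonian structure. A \emph{section} is a finite disjoint union of balls in $Y$ which meets every orbit segment of some fixed length.

\begin{Lemma}
\label{lem:section}
Let $C\subset Y$ be compact, let $\Sigma$ be a finite union of balls in $Y$, and let $\eta>0$. Every neighborhood of $C$ contains a finite family of disjoint balls of diameter less than $\eta$ which avoids $\Sigma$ and meets the orbit of each point of $C$ at a time in $(0,\eta)$.
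\end{Lemma}

\begin{proof}
Cover $C$ by finitely many sets $B\times[0,\delta]$, where $B$ is a ball and $2\delta<\eta$. We can assume that $B\times[0,2\delta]$ lies in an open flow box of diameter less than $\eta$ inside the given neighborhood. Treat these boxes one at a time. For $z\in B$, the segment $\{z\}\times(\delta,2\delta)$ meets $\Sigma$ and the previously chosen balls in a finite set. So there are a ball $B_z$ centered at $z$ and an open interval $J_z\subset(\delta,2\delta)$ such that $B_z\times J_z$ avoids them. Finitely many $B_z$ cover $B$. Place them at distinct heights chosen from the $J_z$.
\end{proof}

The first return map $P$ of a section $D$ is a piecewise symplectic bijection. Indeed, the return time is bounded. Hence, near a given point of $D$, the first return is given by one of finitely many holonomy maps $h_1,\dots,h_k$ to slightly enlarged balls, listed in the order of time. It equals $h_j$ on the set where $h_j\in D$ and $h_i\notin D$ for $i<j$, and this set is a Boolean combination of half-spaces.

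By Lemma \ref{lem:tower}, the class $[P]$ does not change when balls are added to $D$. By Lemma \ref{lem:section}, any two sections are disjoint from a third one. Therefore
\[
[Y,\omega]:=[P]\in\Lambda
\]
is independent of the section. We write $[Y]$ when the form is understood. The same arguments apply if closed transversals are allowed as components of a section. So the mapping torus of a symplectomorphism $\psi$ of a closed manifold has class $[\psi]$.

\begin{Lemma}
\label{lem:connect}
If $Y$ is connected, every section $D$ lies in a connected transversal.
\end{Lemma}

\begin{proof}
Join the balls into a chain by disjoint embedded arcs. Near its ends each arc should run radially in the enlarged balls, and otherwise it should avoid $D$. Since $\dim Y\geq3$, generic arcs are nowhere tangent to the characteristic vector field $X$. Near every point of the union of $D$ and the arcs there is then a function $f$ which vanishes on this union and has $df(X)>0$. These conditions are convex, so a partition of unity gives such a function near the whole union. Take the component of its zero set that contains $D$.
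\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

In this section an \emph{$\eps$-perturbation} of a hypersurface is the image of an embedding that is isotopic and $\eps$-close to the inclusion.

\subsection{A plug with discontinuous drift}
\label{sec:plug}

We work in a chart \eqref{eq:box}. Let $K=\pi\sum_j a_j|z_j|^2$ with all $a_j>0$, and let $0<k_1<\dots<k_l$. Assume that a neighborhood of the ellipsoid $\{K\leq k_l\}$ is symplectically embedded in $\Delta$. Let $F\colon[0,\infty)\to\R$ be a continuous function which vanishes on $[k_l,\infty)$ and is affine on each interval of the complement of the $k_i$.

\begin{Lemma}
\label{lem:plug}
Let $J\subset(0,\delta)$ be an open interval and let $\eps>0$. Assume that $\max|F|$ is smaller than a constant depending only on $J$, $\eps$ and the chart. Then $Y$ has an $\eps$-perturbation, supported over a compact subset of $\Delta\times J$, with the following properties.
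\begin{enumerate}[label=(\alph*)]
\item It contains $2l$ disjoint closed invariant submanifolds, the \emph{cores}. Each of them is a copy of an ellipsoid $\{K=k_i\}$ with its characteristic foliation. Outside the cores, $t$ increases strictly along the characteristics in the box.
\item A characteristic entering the box at a point $z$ with $K(z)\in\{k_1,\dots,k_l\}$ never leaves it.
\item Any other characteristic entering at $z$ leaves at $\varphi_K^{F'(K(z))}(z)$ if $z$ lies in the ellipsoid $\{K\leq k_l\}$, and at $z$ otherwise.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $h(k,t)$ be the unique real solution $y$ of
\[
y^3+t^2y=k .
\]
The function $h$ is continuous, odd in $k$ and smooth away from the origin. Its graph is a smooth surface, also at the origin, because it is the graph of $k$ as a function of $(t,y)$. We have $|h|\leq|k|/t^2$ and $h(r^3k,rt)=rh(k,t)$ for $r>0$. Hence
\[
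\int_\R h(k,t)^2\,dt=\kappa|k|
\]
with a constant $0<\kappa<\infty$.

Let $\chi(k,t)=\chi_0(k)\chi_0(t)$, where $\chi_0$ is a cut-off function with small support, equal to $1$ near $0$. We claim that
\begin{equation}
\label{eq:kink}
\int_\R\chi h^2\,dt-\kappa|k|\quad\text{is a smooth function of }k.
\end{equation}
Only $k$ near $0$ matters, and there the expression equals $-\int(1-\chi_0(t))h^2\,dt$. For $t\neq0$ we have $h=t\,w(k/t^3)$, where $w$ is the smooth inverse of $v\mapsto v^3+v$. Since $w(0)=0$, every $k$-derivative of $h^2$, including the zeroth, is $O(t^{-4})$ as $|t|\to\infty$, uniformly in small $k$. This proves \eqref{eq:kink}.

Choose $b_i\in\R$ such that $F(k)-b_i\kappa|k-k_i|$ is smooth near $k_i$. Choose $2l$ distinct points $t_i,t_i'\in J$, and set
\[
u_i(k,t)=(\chi h)(k-k_i,t-t_i)+\big(\chi\,(b_ih^2-h)\big)(k-k_i,t-t_i').
\]
We take the support of $\chi$ so small that these $2l$ terms are uniformly small and supported in disjoint subintervals of $J$ and in $k>0$. The two terms linear in $h$ cancel after integration in $t$. So by \eqref{eq:kink}
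\[
R(k)=F(k)-\sum_i\int u_i(k,t)\,dt
\]
is smooth. It is uniformly small when $F$ is. Let $\beta(t)$ be a bump function of integral one, fixed in advance and supported in a part of $J$ not used by the $u_i$. Put
\[
u=\sum_iu_i+R(k)\beta(t),\qquad\text{so that}\qquad\int u(k,t)\,dt=F(k).
\]

We replace $\{y=0\}$ by the graph $y=u(K(z),t)$. The function $u$ is smooth except at the points $(k_i,t_i)$ and $(k_i,t_i')$. Near the first point its graph is a translate of the graph of $h$. Near the second it is the image of such a translate under the local diffeomorphism $y\mapsto b_iy^2-y$. As $k_i$ is a regular value of $K$, the new hypersurface is smooth.

If $t^2$ is replaced by $t^2+s$ in the definition of $h$, the hypersurface moves in a smooth family, and for $s>0$ it is the graph of a small smooth function. Taking $s$ close to $0$, we see that the hypersurface is an $\eps$-perturbation.

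The cores are the sets $\{K=k_i,\ t=t_i,\ y=0\}$ and $\{K=k_i,\ t=t_i',\ y=0\}$. Along a core the conormal of the hypersurface is $dK$. So the characteristic direction there is $X_K$, and the core is invariant. Off the cores the characteristics are spanned by
\[
\partial_t+\partial_ku(K,t)\,X_K .
\]
This gives (a) and shows that $K$ is a first integral. A characteristic with $K=k_i$ cannot pass $t=t_i$ without entering a core, which gives (b). Any other characteristic moves along the flow of $K$ for the total time $\int\partial_ku\,dt=F'(K)$, which gives (c).
\end{proof}

We need two special cases. In the first, $l=1$, $F=0$ and the $a_j$ are rationally independent. We call this perturbation a \emph{trap}. It captures the characteristics through the boundary of the ellipsoid and does not change the exit point of any other. Its cores contain exactly $2m$ closed characteristics.

In the second, $K=\pi|z|^2$, so that $\varphi_K^1=\id$. A \emph{rotation} of $\Delta$ is a map equal to $\varphi_K^a$ on a ball $\{K\leq k_l\}\subset\Delta$, for some $a\in(0,1)$, and to the identity elsewhere. Take for $F$ a sawtooth function on $[0,k_l]$ whose slopes are alternately $a$ and $a-1$. With enough teeth $F$ is as small as we wish. Both slopes give the same map $\varphi_K^a$, so the holonomy in (c) is the rotation. Using disjoint intervals $J$ for the factors, we obtain the following.

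\begin{Corollary}
\label{cor:realize}
Let $g$ be a product of rotations of $\Delta$ and let $\eps>0$. Then $Y$ has an $\eps$-perturbation, supported over a compact subset of $\Delta\times(0,\delta)$, in which a characteristic entering at $z$ either never leaves or leaves at $g(z)$. The first case occurs for a set of $z$ of measure zero. The closed characteristics contained in the box lie in finitely many disjoint closed invariant submanifolds of codimension two.
\end{Corollary}

\subsection{The group generated by rotations}
\label{sec:rot}

Let $\Delta$ be a connected symplectic manifold of dimension $2m$.

\begin{Proposition}
\label{prop:three}
Every three-cycle of $\Delta$ is a product of rotations.
\end{Proposition}

\begin{proof}
Let the three-cycle be given by $\phi_1,\phi_2,\phi_3\colon A\to\Delta$. After cutting $A$, we can assume that $A$ is a piece of a small open ball $V\subset\R^{2m}$ and that the $\phi_i$ extend to symplectic embeddings of $V$. We can also assume that there are four more such embeddings $\phi_4,\dots,\phi_7$, whose images are disjoint from each other and from the first three. The permutation $(123)$ lies in the group generated by the cycles $(i45)$, $i\leq3$. For each such $i$, the five embeddings $\phi_i,\phi_4,\dots,\phi_7$ have disjoint images.

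After renumbering, it is thus enough to consider symplectic embeddings $\phi_1,\dots,\phi_5$ of $V$ with disjoint images. Let $\mathcal S$ be the family of pieces $A$ of $V$ such that $s_A$ is a product of rotations for every even permutation $s$. We will show that $\mathcal S$ contains all pieces.

For the commutators we have $[s_A,s'_B]=[s,s']_{A\cap B}$. The alternating group on five letters is perfect, so $\mathcal S$ is closed under intersections. It is then closed under differences and unions, because
\[
s_{A\setminus B}=s_A\,(s_{A\cap B})^{-1}\qquad\text{and}\qquad s_{A\cup B}=s_{A\setminus B}\,s_B .
\]

Next we produce elements of $\mathcal S$. In a Darboux chart of $\Delta$ fix a short vector $v\neq 0$. Let $E_\pm$ be the closed balls with centers $\pm v$ and radii $r_\pm\geq|v|$, and let $b_\pm$ be their rotations by half a turn. Thus $b_\pm(z)=\pm2v-z$ on $E_\pm$. As $r_\pm\to|v|$, the lens $L=E_+\cap E_-$ shrinks to the origin. For a small lens, $b_\pm(L)$ is disjoint from $E_\mp$. Then $b_\pm$ is the product of the transposition of $L$ and $b_\pm(L)$ with an involution supported in $E_\pm\setminus(L\cup b_\pm(L))$. These two involutions commute with each other and with both transpositions. Hence $(b_+b_-)^2$ is a three-cycle of $L$, $b_+(L)$, $b_-(L)$, with the identifications $z\mapsto\pm2v-z$.

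Let $p\in V$ and let $\gamma\colon(\R^{2m},0)\to(V,p)$ be a symplectic germ. Given distinct indices $i,j,k$, by (F1) there is a Hamiltonian diffeomorphism $\Phi$ of $\Delta$ such that, for $z$ near $0$,
\[
\Phi(z)=\phi_i\gamma(z),\qquad \Phi(2v-z)=\phi_j\gamma(z),\qquad\Phi(-2v-z)=\phi_k\gamma(z).
\]
Conjugation by $\Phi$ sends rotations to rotations. Since three-cycles generate the alternating group, $\gamma(L)\in\mathcal S$ for all sufficiently small lenses $L$.

With $r_\pm>|v|$ this shows that $\mathcal S$ contains arbitrarily small neighborhoods of $p$. With $r_+=|v|<r_-$, the lens is a half-space near $0$. So, by (F1) and the choice of $\gamma$, the family $\mathcal S$ contains a set which agrees near $p$ with any given half-space having $p$ on its boundary. Consequently, for every piece $A$, each $p\in\bar A$ has a neighborhood $L_p$ with $A\cap L_p\in\mathcal S$. Finitely many of these sets cover $A$, and hence $A\in\mathcal S$.
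\end{proof}

We do not know whether every transposition is a product of rotations. The next lemma is the substitute.

\begin{Lemma}
\label{lem:sign}
Let $B\subset\Delta$ be a ball and let $T$ be a product of transpositions of $\Delta$. Then, modulo the normal subgroup generated by three-cycles, $T$ is equal to a piecewise symplectic bijection $\tau$ of $B$ with $\tau(z)\in\{z,-z\}$ for all $z\in B$.
\end{Lemma}

\begin{proof}
Such maps $\tau$ form a group, so we can assume that $T$ is one transposition, given by $\phi_1,\phi_2\colon A\to\Delta$. After cutting $A$, we can also assume that the two images are very small. Then there is a symplectic embedding $\phi_3\colon A\to B$ such that $\phi_1,\phi_2,\phi_3$ and $\phi_4=-\phi_3$ have disjoint images. Since $(12)(34)$ is a product of two three-cycles, we can take $\tau=(34)_A$.
\end{proof}

\subsection{Vanishing of the class}
\label{sec:vanishing}

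The aim of this section is the following statement.

\begin{Proposition}
\label{prop:zero}
For every Hamiltonian structure on a closed oriented manifold, $[Y,\omega]=0$.
\end{Proposition}

\begin{Lemma}
\label{lem:homotopy}
The class $[Y,\omega]$ is locally constant on the space of Hamiltonian structures in a given cohomology class. In particular, isotopic hypersurfaces in a symplectic manifold have the same class.
\end{Lemma}

\begin{proof}
A cohomologous form $C^\infty$-close to $\omega$ is $\omega+d\beta$ with $\beta$ $C^\infty$-small. Fix a partition of unity $\{\chi_j\}$ such that each support lies in the interior of a flow box over a ball. This condition is open in $\omega$. Adding the forms $d(\chi_j\beta)$ one at a time, we can therefore assume that $\beta$ is small and supported in the interior of a flow box $B\times[0,1]$ of $\omega$.

The holonomies through this box of the forms $\omega+s\,d\beta$, $s\in[0,1]$, form a symplectic isotopy $g_s$ with compact support in the interior of $B$. It is Hamiltonian, since $H^1_c(\R^{2m})=0$. Apply Lemma \ref{lem:section} to the complement of a slightly larger open box, and add the ball $B\times\{0\}$. We obtain a section for both $\omega$ and $\omega+d\beta$ which avoids $B\times(0,1]$. The two return maps are $P$ and $P\circ g_1$, and $[g_1]=0$ by Lemma \ref{lem:calabi}.
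\end{proof}

\begin{Lemma}
\label{lem:sphere}
A round sphere in $\C^n$ has class zero.
\end{Lemma}

\begin{proof}
Cut a section into pieces $D_1,\dots,D_k$ on each of which the Hopf projection is injective. From each $D_i$ remove the points whose orbits meet some $D_j$ with $j<i$. What remains is a piece that meets each orbit exactly once. Its return map is the identity, and Lemma \ref{lem:tower} applies.
\end{proof}

\begin{Lemma}
\label{lem:morse}
If $Y$ is the boundary of a compact symplectic manifold, then $[Y]=0$.
\end{Lemma}

\begin{proof}
Choose a Morse function $f$ with distinct critical values which has $Y$ as its regular maximal level. Orient the characteristics of the levels by $X_f$. By Lemma \ref{lem:homotopy} the class of a level can change only at critical values. The lowest levels are empty, so it suffices to show that the jump at every critical point is zero.

\smallskip
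\noindent\emph{Step 1: the jump depends only on the germ of the function.} Let $f$ and $f'$ be two such functions, possibly on different manifolds, with critical value $0$. Suppose that they agree in Darboux charts $\{|x|<5r\}$ centered at the critical points. Let $\chi$ be a cut-off function supported in $\{|x|<r\}$ and equal to $1$ near $0$. For small $c>0$, the sets
\[
Y_\pm=\{f=\pm c\chi\}\qquad\text{and}\qquad Y'_\pm=\{f'=\pm c\chi\}
\]
are smooth hypersurfaces, isotopic to the levels $\pm c$. Inside the chart $Y_\pm=Y'_\pm$. Outside $\{|x|<r\}$ we have $Y_+=Y_-$ and $Y'_+=Y'_-$. We need to show that
\begin{equation}
\label{eq:excision}
[Y_+\sqcup Y'_-]=[Y_-\sqcup Y'_+].
\end{equation}

Apply Lemma \ref{lem:section} first to the part $2r\leq|x|\leq4r$, which is common to the four hypersurfaces. Then apply it to the two inner parts $|x|\leq2r$ and to the two outer parts, avoiding the balls already chosen. This gives sections of all four hypersurfaces. We take $\eta$ so small that all balls and first-return segments meeting $\{|x|\leq4r\}$ have diameter less than $r/10$. Call a ball \emph{inner} if it lies in $\{|x|<3r\}$, and \emph{outer} otherwise. The section of $Y_\pm$ is then $I_\pm\sqcup O$ and that of $Y'_\pm$ is $I_\pm\sqcup O'$, where $I_\pm$ consists of inner balls and $O,O'$ of outer ones.

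Both sides of \eqref{eq:excision} are now classes of bijections of $I_+\sqcup I_-\sqcup O\sqcup O'$. These bijections agree on the points that return from an inner ball to an inner one, or from an outer ball to an outer one. The remaining first-return segments lie in $\{5r/2<|x|<7r/2\}$, and they are the same in all four hypersurfaces. Their end points form a piece, of which $I_+\sqcup I_-\sqcup O\sqcup O'$ contains two copies. The two bijections differ by the transposition of these copies. This proves \eqref{eq:excision}.

\smallskip
\noindent\emph{Step 2: induction on the Morse index $k$.} When $k=0$, the level gains a small sphere which is isotopic to a round one in a Darboux chart. The jump is zero by Lemmas \ref{lem:homotopy} and \ref{lem:sphere}.

Let $k\geq1$. Modify the function $|x|^2$ on $\R^{2n}$ near a point of the unit sphere by creating a cancelling pair of critical points, of indices $k-1$ and $k$. By the Morse lemma, we can compose the result with a diffeomorphism supported near the point of index $k$ so that its germ there is, up to a constant and a translation, the given germ of $f$ in a Darboux chart. The levels $1/2$ and $3/2$ are still round spheres. So the two jumps between them add up to zero. The jump at the point of index $k-1$ vanishes by induction. Hence so does the other one, and by Step 1 so does the jump of $f$.
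\end{proof}

This already covers all hypersurfaces in $\R^{2n}$. The general case is reduced to it by the $h$-principle.

\begin{proof}[Proof of Proposition \ref{prop:zero}]
We can assume that $Y$ is connected. Let $\lambda$ be a one-form positive on $\ker\omega$. The bundle $\R\oplus TY$ is symplectic with the form $dr\wedge\lambda+\omega$, and we give it a compatible complex structure. The class $[\omega]$ is pulled back by some map $Y\to(\CP^\infty)^k$. The homology of $(\CP^\infty)^k$ and the complex bordism ring \cite{Mi} are torsion-free and concentrated in even degrees. So the complex bordism of $(\CP^\infty)^k$ vanishes in odd degrees. Thus $Y$ bounds a compact connected manifold $W$ over which both the stable complex structure and the class $[\omega]$ extend.

We now arrange that the unstable complex structure extends too. As $\dim W=2n$, the stable structure is represented by a complex bundle $E$ of rank $n$, which equals $TW$ over $Y$ and is stably isomorphic to $TW$ relative to $Y$. The only obstruction to an isomorphism $E\cong TW$ relative to $Y$ is an integer $d$. It comes from $\pi_{2n}(\mathrm{SO}/\mathrm{SO}(2n))=\mathbb Z$, whose generator corresponds to $TS^{2n}$. Hence the Euler numbers of $E$ and $TW$, relative to the outward normal, differ by $\pm2d$. Take the connected sum of $W$ with $S^1\times S^{2n-1}$ or with $S^2\times S^{2n-2}$, and pull back $E$ and the cohomology class by the collapsing map. These manifolds are stably parallelizable, so all the properties above are retained. The Euler number of $E$ is unchanged, while that of $TW$ changes by $-2$ or $+2$. After finitely many such steps $d=0$.

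Now $W$ carries a non-degenerate two-form which restricts to $\omega$ on $Y$. By (F3), applied to $W$ with an open collar attached, this form is homotopic to a symplectic form $\Omega$ with $[\Omega|_Y]=[\omega]$. The homotopy restricts to a path of two-forms of maximal rank on $Y$. By (F4), the forms $\omega$ and $\Omega|_Y$ are connected by cohomologous Hamiltonian structures. Lemmas \ref{lem:homotopy} and \ref{lem:morse} give $[Y,\omega]=[Y,\Omega|_Y]=0$.
\end{proof}

\subsection{End of the proof}
\label{sec:end}

We perturb $Y$ three times, each time by less than $\eps/3$.

\smallskip
\noindent\emph{Step 1: the new return map.} Fix an irrational number $a\in(0,1)$. Let $D_0$ be a section of $Y$ with return map $P_0$, and let $B_0$ be one of its balls. By Proposition \ref{prop:zero}, applied to $Y$ and to the mapping torus of $\psi$, we have $[P_0]=[\psi]=0$. So there are pieces $A$ and $A'$ such that $P_0\sqcup\id_A$ and $\psi\sqcup\id_{A'}$ are products of transpositions.

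Take a small flow box over a ball $B$, disjoint from $D_0$. Let $B'\subset B$ be a smaller ball which is displaced by the rotation of $B$ through the angle $a$. Add to $D_0$ so many slices of the box that $A\sqcup A'\sqcup N$ embeds piecewise symplectically into the copies of $B'$. Denote the enlarged section by $D$, its return map by $P$, and the embedding of $N$ by $\iota$. By Lemma \ref{lem:tower}, $P$ is a product of transpositions of $D$. So is $\hat\psi=\iota\psi\iota^{-1}$, extended by the identity.

Let $\rho$ be the map which rotates each ball of $D$ through the angle $a$. Let $\sigma$ be the transposition which exchanges $\iota(N)$ and $\rho\iota(N)$ by means of $\rho$. By Lemma \ref{lem:connect}, $D$ lies in a connected transversal $\Delta$, which we can take to be the base of a chart \eqref{eq:box}. By Lemma \ref{lem:sign}, there is a bijection $\tau$ of $B_0$ with $\tau(z)=\pm z$ such that $P^{-1}\tau\hat\psi\sigma$ is a product of three-cycles of $\Delta$. Set
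\[
\Theta=\tau\hat\psi\sigma\rho\qquad\text{and}\qquad g=P^{-1}\Theta .
\]
Then $g$ preserves $D$ and is the identity outside $D$. By Proposition \ref{prop:three}, it is a product of rotations of $\Delta$.

The map $\Theta$ is easy to describe. On $\iota(N)$ it equals $\hat\psi$, which has no periodic points. It preserves the complement of $\iota(N)$ in each ball of $D$, and sends a point $z$ of this complement to $\pm\rho(z)$ or to $\rho^2(z)$. So every iterate of $z$ has the form $\pm\rho^l(z)$ with $l\geq1$. We have no control over the signs or the exponents, but this does not matter: since $a$ is irrational, the only periodic points of $\Theta$ are the centers of the balls.

\smallskip
\noindent\emph{Step 2: realizing $\Theta$.} Apply Corollary \ref{cor:realize} to $g$, and call the resulting hypersurface $Y_1$. Consider the characteristic of $Y_1$ through $z\in D$. Unless it is captured, it leaves the box at $g(z)$ and then follows the old characteristic of $g(z)$. It may cross the box again over $\Delta\setminus D$, where $g$ is the identity. If it is not captured on the way, it returns to $D$ at $P(g(z))=\Theta(z)$. The number of crossings is bounded, so the return takes place for almost all $z$.

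Consider a closed characteristic of $Y_1$ outside the cores. It is never captured and is not contained in the box. It meets $D$, since otherwise it would follow a characteristic of $Y$ that avoids $D$. It therefore passes through a periodic point of $\Theta$. We conclude that all but finitely many closed characteristics of $Y_1$ lie in the union $C$ of the cores.

\smallskip
\noindent\emph{Step 3: the cores.} By Lemma \ref{lem:section}, $Y_1$ has a section $D_1$ disjoint from $D$. Let $\Delta_1$ be a union of slightly larger disjoint open balls, with a flow box $\Delta_1\times(-\delta_1,\delta_1)$ that avoids $D$. Since $C$ is invariant, $C\cap\Delta_1$ is a submanifold of codimension two in $\Delta_1$. Near each of its points it lies in a hypersurface. By (F1), it lies near this point in the boundary of an ellipsoid which is symplectically embedded in $\Delta_1$ and has rationally independent coefficients $a_j$. Finitely many of these boundaries cover the compact set $C\cap D_1$. Insert the corresponding traps in disjoint subintervals of $(0,\delta_1)$, and call the result $Y_2$.

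The cores of the traps contain finitely many closed characteristics. Any other closed characteristic of $Y_2$ crosses the traps without being captured, and with unchanged exit points. It therefore corresponds to a closed characteristic of $Y_1$ which misses $C\cap D_1$, and so does not lie in $C$. By Step 2 there are finitely many of these. Hence $Y_2$ has finitely many closed characteristics. When $2n=4$ we set $Y'=Y_2$. When $2n\geq6$ we obtain $Y'$ from $Y_2$ by Theorem \ref{thm:G}, using flow boxes disjoint from $D$. This proves \textit{(1)} and \textit{(2)}.

Finally, the last two perturbations do not change the exit point of any characteristic that crosses them. By the Poincar\'e recurrence theorem, the characteristics which enter them and never leave form a set of measure zero. Thus the return map of $D$ in $Y'$ equals $\Theta$ almost everywhere. Since $\Theta\circ\iota=\iota\circ\psi$, this proves \textit{(3)}. \qed

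\end{document}
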